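\documentclass[11pt,twoside,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\def\rr{{\mathbb R}}
\def\L{{\mathcal L}}
\def\cv{{\mathcal V}}
\def\cw{{\mathcal W}}
\def\ce{{\mathcal E}}
\def\loc{{\mathrm{loc}}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{{\bf Riesz transforms of the $p$-Laplacian on manifolds for $1<q<2$}
\footnotetext{2020 {\it Mathematics Subject Classification}. Primary 42B20, 35J92; Secondary 58J05, 35K92.
\endgraf{\it Key words and phrases: Riesz transform, $p$-Laplacian, Calder\'on-Zygmund inequality, obstacle problem, maximal regularity}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
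\maketitle

\begin{center}
\begin{minipage}{11.5cm}\small
\noindent{\bf Abstract}.
Let $M$ be a complete manifold and $1<p<\infty$. When the Ricci curvature is bounded below, we show that $\Delta_pu\in L^q_\loc$ implies $|\nabla u|^{p-2}\nabla u\in W^{1,q}_\loc$ for every $1<q<2$, with a scale-invariant estimate and a weak type bound for measure data. This nonlinear Calder\'on-Zygmund theorem appears to be new even on $\rr^n$. With no assumption on the geometry, we also prove its first order counterpart, which for $p=2$ is the Coulhon-Duong conjecture, and maximal $L^q$-regularity for the $p$-heat flow.
\end{minipage}
\end{center}
\tableofcontents

\section{Introduction}

Let $M$ be a complete, connected, non-compact Riemannian manifold of dimension $n\ge2$, with distance $d$, measure $\mu$, covariant derivative $\nabla$ and non-negative Laplace-Beltrami operator $\L$. All functions are real-valued. Boundedness of the Riesz transforms of first and second order amounts to the inequalities
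$$\|\nabla u\|_q\lesssim\|\L^{1/2}u\|_q,\leqno(R_q)$$
$$\|\nabla^2u\|_q\lesssim\|\L u\|_q.\leqno(CZ_q)$$
For $q=2$, integration by parts gives the first on every $M$, and the second when $\Ric\ge0$. The difficulty is to go below $q=2$.

Coulhon and Duong \cite{cd99} proved $(R_q)$ for $1<q<2$ under volume doubling and a Gaussian upper bound, and conjectured in \cite{cd03} that no hypothesis is needed. Non-doubling manifolds with ends were treated by Hassell and Sikora \cite{hs19} and by Jiang, Li and Lin \cite{jll}. The conjecture was recently proved by Chen, Jiang, Li and Li \cite{cjll}, who built on the obstacle method of Ouyang, Spector and Stockdale \cite{oss}; see also \cite{ou,bsd}. An inhomogeneous form of $(CZ_q)$, $1<q<2$, under a lower Ricci bound is due to Cao, Cheng and Thalmaier \cite{cct}.

Our subject is the same passage below the natural exponent for the $p$-Laplacian
$$\Delta_pu=\Div V,\qquad V:=|\nabla u|^{p-2}\nabla u,\qquad 1<p<\infty .$$
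The second order Riesz transform is now the nonlinear map $\Div V\mapsto\nabla V$. Let us recall what is known about it on $\rr^n$. Cianchi and Maz'ya \cite{cm} proved that $\Delta_pu\in L^2_\loc$ if and only if $V\in W^{1,2}_\loc$; see also Lou \cite{lou}. When $\Delta_pu$ is a measure and $p>2-1/n$, Avelin, Kuusi and Mingione \cite{akm} showed that $V\in W^{\sigma,1}_\loc$ for all $\sigma<1$. Balci, Diening and Weimar \cite{bdw} obtained Besov estimates of every order less than one in the plane, for $p\ge2$. Perturbative results of Cordes type are in \cite{gm}.

One expects $V$ to gain a full derivative in $L^q$ between the exponents of \cite{akm} and \cite{cm}. As far as we know, this has remained open. There is no kernel to estimate, and since the map is not sublinear, it cannot be interpolated. Our main result settles the question for all $p$ and $n$. Approximate gradients are defined in Subsection 2.1.

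\begin{thm}\label{main}
Suppose that $\Ric\ge-K$ with $K\ge0$, and let $B=B(x_0,R)$ with $KR^2\le1$. Let $1<p<\infty$, let $u\in W^{1,p}(B)$ be a weak solution of $-\Delta_pu=f$, and put $V=|\nabla u|^{p-2}\nabla u$.

(i) If $f\in L^q(B)$ with $1<q\le2$, then $V\in W^{1,q}(\frac12B)$ and
\begin{equation}\label{local}
\|\nabla V\|_{L^q(\frac12B)}\le C\|f\|_{L^q(B)}+\frac CR\,\mu(B)^{\frac1q-1}\|V\|_{L^1(B)},
\end{equation}
where $C=C(n,p,q)$.

(ii) If $f$ is a finite signed measure on $B$, then $V$ has an approximate gradient on $\frac12B$, and for all $\lambda>0$,
$$\lambda\,\mu\big(\{x\in\tfrac12B:\,|\nabla V|>\lambda\}\big)\le C(n,p)\Big(|f|(B)+\frac1R\|V\|_{L^1(B)}\Big).$$

(iii) If $|f|\log(e+|f|)\in L^1(B)$, then $V\in W^{1,1}(\frac12B)$.
\end{thm}

Cover $M$ by balls of radius $K^{-1/2}/2$, or let $R\to\infty$ if $K=0$. Then \eqref{local} gives, for $u\in W^{1,p}_\loc(M)$ with $\Delta_pu,V\in L^q(M)$,
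\begin{equation}\label{global}
\|\nabla V\|_q\le C(n,p,q)\big(\|\Delta_pu\|_q+\sqrt K\,\|V\|_q\big),\qquad 1<q\le2 .
\end{equation}

The first order theorem needs no curvature assumption. Recall that $\L^{1/2}$ is the Dirichlet-to-Neumann map of the Laplacian on $M_+:=M\times(0,\infty)$. We replace that Laplacian by a nonlinear operator. Write $D=(\nabla,\partial_y)$ for the gradient on $M_+$. Let $F(x,\xi)$, $\xi\in T_xM\times\rr$, be measurable in $x$, convex and $C^1$ in $\xi$, and such that
$$\Lambda^{-1}|\xi|^p\le F(x,\xi)\le\Lambda|\xi|^p .$$
Let $\cw$ be the space of functions $u$ that are of class $W^{1,p}$ on bounded open subsets of $M_+$ and have $Du\in L^p(M_+)$. We denote by $u_0$ the trace of $u$ at $y=0$. We say that $u\in\cw$ has {\em Neumann datum} $f$ if
\begin{equation}\label{neumann}
\int_{M_+}F_\xi(x,Du)\cdot D\varphi\,d\mu\,dy=\int_Mf\varphi_0\,d\mu,\qquad\forall\,\varphi\in\cw\ \mbox{with}\ \varphi_0\in L^1\cap L^\infty .
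\end{equation}
For $F=|\xi|^p/p$, this says that $u$ is $p$-harmonic and $f=-|Du|^{p-2}\partial_yu$ at $y=0$. The map $f\mapsto\nabla u_0$ is the first order Riesz transform.

\begin{thm}\label{first}
Let $1<p<\infty$ and $1\le q\le p'$, and let $u\in\cw$ have Neumann datum $f\in L^q(M)$. Then $u_0$ has an approximate gradient, and
$$\big\||\nabla u_0|^{p-1}\big\|_q\le C\|f\|_q\quad\mbox{if }q>1,\qquad
\big\||\nabla u_0|^{p-1}\big\|_{L^{1,\infty}}\le C\|f\|_1\quad\mbox{if }q=1 .$$
The constant $C$ depends only on $p,q,\Lambda$, and not on $M$ or $n$.
\end{thm}

The method also applies to evolution equations. Let $(X,\mu)$ be $\sigma$-finite and let $\ce:L^2(X)\to[0,\infty]$ be convex and lower semicontinuous, with $\ce(0)=0$. Set $\tau_\epsilon(s)=\max\{-1,\min\{1,s/\epsilon\}\}$, and assume that
$$\int_X(a-b)\,\tau_\epsilon(u-w)\,d\mu\ge0,\qquad\forall\,a\in\partial\ce(u),\ b\in\partial\ce(w),\ \epsilon>0.\leqno(T)$$
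The energy $\frac1p\int_M|\nabla u|^p\,d\mu$ satisfies $(T)$ on every manifold, by the chain rule. So does every $\ce$ whose subdifferential is completely accretive in the sense of \cite{bc}.

\begin{thm}\label{parabolic}
Assume $(T)$. Let $f\in L^2(X\times(0,T))$, and let $u$ be the strong solution of $\partial_tu+\partial\ce(u)\ni f$, $u(0)=0$. Then, on $X\times(0,T)$,
$$\|\partial_tu\|_{L^{1,\infty}}\le4\|f\|_1,\qquad\|\partial_tu\|_q\le C(q)\|f\|_q,\quad1<q\le2.$$
\end{thm}

\begin{rem}\rm
(i) If $p=2$, $F=|\xi|^2/2$ and $h\in W^{1,2}(M)$, then $u=e^{-y\L^{1/2}}h$ has Neumann datum $\L^{1/2}h$. So Theorem \ref{first} contains the theorem of \cite{cjll}, apart from the value of the constant.

(ii) If $\psi$ is Lipschitz on $M$, the integrand
$$F(x,\xi',\xi'')=\tfrac1p\big(|\xi'-\xi''\nabla\psi(x)|^2+|\xi''|^2\big)^{p/2}$$
describes the $p$-Laplacian in $\{y>\psi(x)\}$. In this case Theorem \ref{first} is a nonlinear form of the boundary estimate of Dahlberg and Kenig \cite{dk} for the Neumann problem. We do not estimate non-tangential maximal functions.

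(iii) The right-hand sides in Theorem \ref{main} do not involve the energy of $u$. Hence \eqref{local} passes to any limit of weak solutions with $f_k\to f$ in $L^q$ and $V_k\to V$ in $L^1$. Likewise, part (ii) extends to any $u$ whose truncations $k\tau_k(u)$ lie in $W^{1,p}(B)$ and have $p$-Laplacians of mass at most $m$, with $m$ in place of $|f|(B)$. Indeed, the field associated with $k\tau_k(u)$ is $V\chi_{\{|u|<k\}}$.

(iv) In Theorem \ref{parabolic}, the case $q=2$ is due to Brezis \cite{br} and the linear $L^q$ estimate to Lamberton \cite{la}.

(v) All three theorems concern scalar equations. We do not know how to treat the $p$-Laplace system.
\end{rem}

In this generality the upper ends of the ranges cannot be raised, already for $p=n=2$. For every $q>2$, $(R_q)$ fails on $\rr^2\#\rr^2$ by \cite{cd99}, and \eqref{global} fails on a surface of positive curvature by \cite{mv}.

Let us describe the method. From \cite{oss,cjll} we take the idea that an obstacle problem can replace the Calder\'on-Zygmund decomposition when the quantity to be estimated is local. The penalization and the truncated test functions go back to Brezis and Strauss \cite{bs}. In \cite{oss,cjll} the datum is split into two pieces, and linearity is used to treat them separately. Here we modify the solution instead: we minimize the energy of $w$ plus $\int\ell\,|w-u|$. The minimizer has datum bounded by $\ell$, and it coincides with $u$ outside a small set. This yields a distribution inequality that can be integrated directly, with no interpolation. For Theorem \ref{main} we let $\ell$ blow up at $\partial B$, at a rate matched to a weighted $L^2$ estimate. This localizes the argument for all $p>1$ at once.

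Section 2 contains the decomposition, and Section 3 the estimates at the natural exponent. Theorem \ref{main} is proved in Section 4, and Theorems \ref{first} and \ref{parabolic} in Section 5.

We write $r'=r/(r-1)$, and $A\lesssim B$ for $A\le CB$, where $C$ may depend on the parameters allowed in the statement being proved. We often omit the measure from integrals, and the variable $x$ from $F$.

\section{Preliminaries}

\subsection{Approximate gradients and level sets}

Two functions or vector fields in $W^{1,1}_\loc$ have the same gradient a.e. on the set where they agree. We say that a measurable function or vector field $h$ {\em has an approximate gradient} if there are $h_k\in W^{1,1}_\loc$ with $\mu(\{h\ne h_k\})\to0$. We then set $\nabla h:=\nabla h_k$ on $\{h=h_k\}$. This defines $\nabla h$ a.e., and $\nabla h=\nabla\tilde h$ a.e. on $\{h=\tilde h\}$ for every $\tilde h\in W^{1,1}_\loc$. In particular, $\nabla h$ is the weak gradient when $h\in W^{1,1}_\loc$.

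For a function $f$ on a measure space $(X,\mu)$ and $1<r<\infty$, put
$$\Theta_r(\lambda):=\int_X\min\Big\{\frac{|f|}\lambda,\Big(\frac{|f|}\lambda\Big)^r\Big\}\,d\mu,\qquad\lambda>0 .$$
Clearly
\begin{equation}\label{theta1}
\Theta_r(\lambda)\le\lambda^{-q}\|f\|_q^q,\qquad1\le q\le r,
\end{equation}
and by Fubini's theorem,
\begin{equation}\label{theta2}
\int_0^\infty\lambda^{q-1}\Theta_r(\lambda)\,d\lambda=\Big(\frac1{q-1}+\frac1{r-q}\Big)\|f\|_q^q,\qquad1<q<r .
\end{equation}

\begin{lem}\label{young}
Let $\ell,\tau$ be functions on $X$ with $\ell\ge\lambda>0$ and $|\tau|\le1$. If $\int\ell|\tau|^{r'}$ is finite and at most $\int|f||\tau|$, then
$$\int\ell|\tau|^{r'}\le r\lambda\,\Theta_r(\lambda).$$
\end{lem}
\begin{proof}
Where $|f|>\lambda$, we use $|f||\tau|\le|f|$. Elsewhere, Young's inequality gives $|f||\tau|\le\lambda(|f|/\lambda)^r+\ell|\tau|^{r'}/r'$. Thus $\int\ell|\tau|^{r'}\le\lambda\Theta_r(\lambda)+\frac1{r'}\int\ell|\tau|^{r'}$.
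\end{proof}

\subsection{A nonlinear obstacle decomposition}

We treat two settings together.

\smallskip
(I) $X=Y=B$, $\cv=W^{1,p}_0(B)$, $D=\nabla$, $F=|\xi|^p/p$ and $\varphi_0:=\varphi$. The function $u$ is as in Theorem \ref{main}, and $r=2$.

\smallskip
(II) $X=M$, $Y=M_+$, $\cv=\cw$, and $\varphi_0$ is the trace. The function $u$ is as in Theorem \ref{first}, and $r=p'$.

\smallskip
In both settings, when $f$ is a function,
\begin{equation}\label{eq-u}
\int_YF_\xi(Du)\cdot D\varphi=\int_Xf\varphi_0,\qquad\forall\,\varphi\in\cv\ \mbox{with}\ \varphi_0\in L^1\cap L^\infty .
\end{equation}
If $f$ is a measure in (I), the left-hand side is at most $|f|(B)\|\varphi\|_\infty$, and we set $\Theta_2(\lambda):=|f|(B)/\lambda$. In (I), both facts follow by approximating $\varphi$ boundedly by functions in $C_c^\infty(B)$.

Convexity and the growth condition give $|F_\xi(\xi)|\lesssim|\xi|^{p-1}$. The space $\cv$ is stable under composition with piecewise linear Lipschitz functions vanishing at $0$. We shall also use the following consequence of the Poincar\'e inequality on bounded sets and of the compactness of the Sobolev and trace embeddings.

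\smallskip
$(*)$ If $v_k\in\cv$, and $\|Dv_k\|_p$ and $\int_X(|v_{k,0}|-1)_+$ are bounded, then there is $v\in\cv$ such that, along a subsequence, $Dv_k\to Dv$ weakly in $L^p$ and $v_{k,0}\to v_0$ a.e.

\begin{prop}\label{obstacle}
Let $\lambda>0$, and let $\ell\ge\lambda$ be a continuous function on $X$. There are $v\in\cv$ and a function $g$ on $X$ such that, with $w:=u-v$ and $\Omega:=\{v_0\ne0\}$, the following hold.

(a) For all $\varphi\in\cv$ with $\ell\varphi_0\in L^1(X)$,
\begin{equation}\label{subgrad}
\int_YF(Dw+D\varphi)\ge\int_YF(Dw)+\int_Xg\varphi_0 .
\end{equation}

(b) $|g|\le\ell$ a.e. on $X$, and $|g|=\ell$ a.e. on $\Omega$.

(c) $\displaystyle\int_X\ell^{1-r}|g|^r\le r\lambda\,\Theta_r(\lambda)$.
\end{prop}
\begin{proof}
{\bf Step 1: Penalization}. For $0<\epsilon<1$, let
$$b_\epsilon(s)=|\tau_\epsilon(s)|^{r'-1}\sgn s,\qquad j_\epsilon(s)=\int_0^sb_\epsilon(t)\,dt .$$
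Then $j_\epsilon$ is convex and $C^1$, and
$$\max\Big\{(|s|-\epsilon)_+,\ \frac\epsilon{r'}|\tau_\epsilon(s)|^{r'}\Big\}\le j_\epsilon(s)\le|s| .$$
Put $E(z)=\int_YF(Du-Dz)$. By $(*)$, weak lower semicontinuity and Fatou's lemma, the functional $E(z)+\int_X\ell\,j_\epsilon(z_0)$ has a minimizer $v_\epsilon\in\cv$. Comparison with $z=0$ gives
\begin{equation}\label{energy}
E(v_\epsilon)+\int_X\ell\,j_\epsilon(v_{\epsilon,0})\le E(0)<\infty .
\end{equation}
Let $g_\epsilon=\ell\,b_\epsilon(v_{\epsilon,0})$. Since $|b_\epsilon|\le1$, we may differentiate in any direction $\varphi\in\cv$ with $\ell\varphi_0\in L^1$, and obtain
\begin{equation}\label{euler}
\int_YF_\xi(Du-Dv_\epsilon)\cdot D\varphi=\int_Xg_\epsilon\varphi_0 .
\end{equation}

Next let $z\in\cv$ with $\ell z_0\in L^1$. Compare $v_\epsilon$ with $v_\epsilon+t(z-v_\epsilon)$, use the convexity of $E$, divide by $t$ and let $t\downarrow0$. The difference quotients of $j_\epsilon$ are monotone in $t$ and at most $|z_0|$. Hence monotone convergence gives
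\begin{equation}\label{ineq}
E(v_\epsilon)+\int_Xg_\epsilon v_{\epsilon,0}\le E(z)+\int_Xg_\epsilon z_0 .
\end{equation}

{\bf Step 2: The uniform bound}. Write $\tau=\tau_\epsilon(v_{\epsilon,0})$. By \eqref{energy}, $\int\ell|\tau|^{r'}<\infty$. For $0<\delta<1$, let $\beta(s)=(|\tau_\epsilon(s)|-\delta)_+\sgn s$ and $\varphi=\beta(v_\epsilon)$. Then $\varphi_0$ is bounded and $\ell\varphi_0\in L^1$, so $\varphi$ is admissible in both \eqref{eq-u} and \eqref{euler}. Since $\beta'\ge0$ and $F_\xi$ is monotone,
$$\int_Y\big[F_\xi(Du)-F_\xi(Du-Dv_\epsilon)\big]\cdot Dv_\epsilon\,\beta'(v_\epsilon)\ge0 .$$
Therefore
$$\int_X\ell|\tau|^{r'-1}(|\tau|-\delta)_+=\int_Xg_\epsilon\varphi_0\le\int_X|f||\tau| .$$
If $f$ is a measure, the last term is replaced by $|f|(B)$. Let $\delta\downarrow0$, and apply Lemma \ref{young} if $f$ is a function. As $|g_\epsilon/\ell|^r=|\tau|^{r'}$, we find in either case
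\begin{equation}\label{uniform}
\int_X\ell\,|g_\epsilon/\ell|^r\le r\lambda\,\Theta_r(\lambda).
\end{equation}

{\bf Step 3: Passage to the limit}. By \eqref{energy} and $(*)$, along a sequence $\epsilon\to0$ we have $Dv_\epsilon\to Dv$ weakly in $L^p$ and $v_{\epsilon,0}\to v_0$ a.e., for some $v\in\cv$. We may also assume that $g_\epsilon/\ell\to\sigma$ weakly$^*$ in $L^\infty$. Put $g=\ell\sigma$.

On $\Omega$ we have $g_\epsilon/\ell\to\sgn v_0$ a.e., which gives (b). Part (c) follows from \eqref{uniform} by weak lower semicontinuity. Finally, $0\le g_\epsilon v_{\epsilon,0}\to\ell|v_0|=gv_0$ a.e. So \eqref{ineq} and Fatou's lemma yield
$$E(v)+\int_Xgv_0\le E(z)+\int_Xgz_0$$
whenever $z\in\cv$ and $\ell z_0\in L^1$. The choice $z=0$ shows that $\ell v_0\in L^1$. The choice $z=v-\varphi$ then gives (a).
\end{proof}

\section{Estimates at the natural exponent}

\subsection{A weighted $L^2$ estimate}

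The estimates in Theorem \ref{main} are invariant under multiplying the metric or the measure by a constant. In this subsection and in Section 4 we therefore assume that
$$R=1,\qquad\Ric\ge-1,\qquad\mu(B)=1 .$$
Put $\rho(x)=1-d(x,x_0)$ and $\nu=\max\{n,3\}$. By \cite[Theorem 3.1]{sc},
\begin{equation}\label{sobolev}
\|\phi\|_{2\nu/(\nu-2)}\le C(n)\big(\|\nabla\phi\|_2+\|\phi\|_2\big),\qquad\forall\,\phi\in W^{1,2}_0(B).
\end{equation}

The following is a weighted Riemannian version of the local estimate in \cite{cm}. We give the proof, because the powers of $\rho$ matter later.

\begin{prop}\label{weighted}
Let $w\in W^{1,p}(B)$ solve $-\Delta_pw=g$ with $g\in L^\infty_\loc(B)$, and put $W=|\nabla w|^{p-2}\nabla w$. Then $W\in W^{1,2}_\loc(B)$, and there is $C_1=C_1(n,p)\ge1$ such that
$$\int_B\rho^{\nu+2}|\nabla W|^2+\int_B\rho^\nu|W|^2\le C_1\int_B\rho^{\nu+2}g^2+C_1\Big(\int_B|W|\Big)^2 .$$
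\end{prop}
\begin{proof}
{\bf Step 1: Regularization}. Let $\eta\ge0$ be Lipschitz with compact support in $B$, and choose a smooth open set $U$ with $\operatorname{supp}\eta\subset U\Subset B$. Take uniformly bounded smooth functions $g_\epsilon$ that converge to $g$ a.e. on $U$. For $0<\epsilon<1$, let $w_\epsilon\in w+W^{1,p}_0(U)$ solve
$$-\Div Z_\epsilon=g_\epsilon,\qquad Z_\epsilon:=(\epsilon+|\nabla w_\epsilon|^2)^{(p-2)/2}\nabla w_\epsilon .$$
The $w_\epsilon$ are bounded in $W^{1,p}(U)$. By the local boundedness theorem \cite{se} and the interior $C^{1,\alpha}$ estimate \cite{to}, they are bounded in $C^{1,\alpha}$ on compact subsets of $U$, uniformly in $\epsilon$. Each $w_\epsilon$ is smooth in $U$ by Schauder theory. Any limit point solves the same Dirichlet problem as $w$, and so equals $w$. Thus $Z_\epsilon\to W$ locally uniformly in $U$.

{\bf Step 2: A Caccioppoli inequality}. Write $Z=Z_\epsilon$ and $S=\nabla^2w_\epsilon$. Then $\nabla Z=PS$, where
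$$P=(\epsilon+|\nabla w_\epsilon|^2)^{(p-2)/2}\Big(I+(p-2)\frac{\nabla w_\epsilon\otimes\nabla w_\epsilon}{\epsilon+|\nabla w_\epsilon|^2}\Big).$$
The eigenvalues $p_i$ of $P$ are positive, and their ratios are at most $\kappa:=\max\{p-1,1/(p-1)\}$. Since $S$ is symmetric, in an orthonormal eigenbasis of $P$ we have
$$\tr\big((\nabla Z)^2\big)=\sum_{i,j}p_ip_jS_{ij}^2\ge\kappa^{-1}\sum_{i,j}p_i^2S_{ij}^2=\kappa^{-1}|\nabla Z|^2 .$$
Every smooth vector field satisfies
$$\Div\big(\nabla_ZZ-(\Div Z)Z\big)=\tr\big((\nabla Z)^2\big)-(\Div Z)^2+\Ric(Z,Z).$$
Integrating against $\eta^2$, we get
$$\kappa^{-1}\int\eta^2|\nabla Z|^2\le\int\eta^2\big(g_\epsilon^2+|Z|^2\big)+2\int\eta|\nabla\eta||Z|\big(|\nabla Z|+|g_\epsilon|\big).$$
Apply Young's inequality and let $\epsilon\to0$. It follows that $W\in W^{1,2}_\loc(B)$ and
\begin{equation}\label{cacc}
\int\eta^2|\nabla W|^2\lesssim\int\eta^2g^2+\int\big(\eta^2+|\nabla\eta|^2\big)|W|^2 .
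\end{equation}

{\bf Step 3: From $L^2$ to $L^1$}. For $\delta>0$, let $\zeta=(\rho-\delta)_+$ and $\eta=\zeta^{(\nu+2)/2}$, so that $\eta+|\nabla\eta|\lesssim\zeta^{\nu/2}$. Put
$$G=\|\rho^{(\nu+2)/2}g\|_2,\qquad Q=\|\zeta^{\nu/2}W\|_2<\infty .$$
By \eqref{cacc}, and by \eqref{sobolev} for $\phi=\eta|W|$,
$$\|\eta\nabla W\|_2+\|\eta W\|_{2\nu/(\nu-2)}\lesssim G+Q .$$
Now $\zeta^\nu|W|^2=(\eta|W|)^{2\nu/(\nu+2)}|W|^{4/(\nu+2)}$. H\"older's inequality with exponents $\frac{\nu+2}{\nu-2}$ and $\frac{\nu+2}4$ therefore gives
$$Q\lesssim(G+Q)^{\nu/(\nu+2)}\|W\|_1^{2/(\nu+2)} .$$
Hence $Q\lesssim G+\|W\|_1$, and the same bound holds for $\|\eta\nabla W\|_2$. Letting $\delta\to0$ completes the proof.
\end{proof}

\subsection{A Rellich inequality}

The next estimate uses only the fact that $F$ does not depend on $y$. It requires no boundary regularity of the solution.

\begin{prop}\label{rellich}
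Let $w\in\cw$ and $g\in L^{p'}(M)$. Suppose that \eqref{subgrad} holds, in setting (II), for all $\varphi\in\cw$ with $\varphi_0\in L^1\cap L^\infty$. Then $w_0\in W^{1,p}_\loc(M)$ and
$$\|\nabla w_0\|_p^p\le\Lambda^{p'}\|g\|_{p'}^{p'} .$$
\end{prop}
\begin{proof}
First, \eqref{subgrad} extends to all $\varphi\in\cw$ with $\varphi_0\in L^p$. Indeed, the functions $\varphi^k=\min\{(|\varphi|-1/k)_+,k\}\sgn\varphi$ are admissible, and $D\varphi^k\to D\varphi$ and $\varphi^k_0\to\varphi_0$ in $L^p$.

For $s>0$, put $e(s)=\int_0^s\int_M|Dw|^p$, and take $\varphi(x,y)=w(x,y+s)-w(x,y)$. Then $\varphi_0=\int_0^s\partial_yw\,dy$, so $\|\varphi_0\|_p\le s^{1/p'}e(s)^{1/p}$. The energy of $w+\varphi$ is the energy of $w$ on $\{y>s\}$. Hence \eqref{subgrad} gives
$$\Lambda^{-1}e(s)\le\int_0^s\int_MF(Dw)\le-\int_Mg\varphi_0\le\|g\|_{p'}\,s^{1/p'}e(s)^{1/p},$$
that is, $e(s)/s\le\Lambda^{p'}\|g\|_{p'}^{p'}$.

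The averages $h_s=\frac1s\int_0^sw(\cdot,y)\,dy$ satisfy $\|\nabla h_s\|_p^p\le e(s)/s$, and they converge to $w_0$ in $L^p_\loc(M)$ as $s\to0$. The claim follows by weak compactness.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Outline of the proof}

We keep the normalization of Subsection 3.1, and write $\Theta=\Theta_2$. For each $\lambda$ we apply Proposition \ref{obstacle} with $\ell=\lambda\rho^{-\nu}$. This gives a field $W_\lambda\in W^{1,2}_\loc(B)$ that equals $V$ outside a small set $\Omega_\lambda$.

Proposition \ref{weighted} controls $\nabla W_\lambda$ up to the term $\|W_\lambda\|_1$. The part of this term that comes from $\Omega_\lambda$ is not known in advance, but the choice of $\ell$ allows us to absorb it. We then obtain a distribution inequality for the approximate gradient of $V$. In the last step we show that this gradient is the weak one.

\subsection{Estimate of the good part}

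Let $m=|f|(B)$, which is $\|f\|_1$ if $f$ is a function, and set
$$\lambda_0:=8C_1m+\|V\|_1 .$$
We may assume that $\lambda_0>0$.

\begin{lem}\label{good}
For each $\lambda\ge\lambda_0$, there are $W_\lambda\in W^{1,2}(\frac12B)$ and $\Omega_\lambda\subset B$ such that $W_\lambda=V$ a.e. on $\frac12B\setminus\Omega_\lambda$, and
\begin{equation}\label{good-est}
\mu(\Omega_\lambda)\le2\Theta(\lambda),\qquad\int_{\frac12B}\big(|W_\lambda|^2+|\nabla W_\lambda|^2\big)\lesssim\lambda^2\Theta(\lambda)+\|V\|_1^2 .
\end{equation}
\end{lem}
\begin{proof}
Let $v,w,g$ and $\Omega_\lambda:=\Omega$ be given by Proposition \ref{obstacle} in setting (I), with $\ell=\lambda\rho^{-\nu}$. Put $W_\lambda=|\nabla w|^{p-2}\nabla w$. Since $\nabla v=0$ a.e. on $\{v=0\}$, we have $W_\lambda=V$ a.e. outside $\Omega_\lambda$.

Part (a), applied to $t\varphi$ with $\varphi\in C_c^\infty(B)$ and $t\to0$ from both sides, shows that $-\Delta_pw=g$. By (b), $g\in L^\infty_\loc(B)$. Parts (c) and (b) give
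\begin{equation}\label{two}
\int_B\rho^\nu g^2\le2\lambda^2\Theta(\lambda),\qquad\int_{\Omega_\lambda}\rho^{-\nu}\le2\Theta(\lambda).
\end{equation}
As $\rho\le1$, the bound for $\mu(\Omega_\lambda)$ follows.

Let $J=\int_B\rho^{\nu+2}|\nabla W_\lambda|^2+\int_B\rho^\nu|W_\lambda|^2$. By Proposition \ref{weighted} and \eqref{two},
$$J\le2C_1\lambda^2\Theta(\lambda)+C_1\|W_\lambda\|_1^2 .$$
In particular $J<\infty$, because $w\in W^{1,p}(B)$. On the other hand, the Cauchy-Schwarz inequality and \eqref{two} yield
$$\|W_\lambda\|_1\le\|V\|_1+\Big(\int_{\Omega_\lambda}\rho^{-\nu}\Big)^{1/2}\Big(\int_B\rho^\nu|W_\lambda|^2\Big)^{1/2}\le\|V\|_1+\big(2\Theta(\lambda)J\big)^{1/2}.$$
Consequently,
$$J\le2C_1\lambda^2\Theta(\lambda)+2C_1\|V\|_1^2+4C_1\Theta(\lambda)J .$$
Since $\Theta(\lambda)\le m/\lambda\le1/(8C_1)$, the last term is at most $J/2$ and can be absorbed. Finally, $\rho\ge1/2$ on $\frac12B$, and \eqref{good-est} follows.
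\end{proof}

\subsection{The distribution inequality}

As $\mu(\Omega_\lambda)\to0$, the field $V$ has an approximate gradient on $\frac12B$, equal to $\nabla W_\lambda$ a.e. outside $\Omega_\lambda$. Put $H=|V|+|\nabla V|$ on $\frac12B$. By Lemma \ref{good} and Chebyshev's inequality,
\begin{equation}\label{distribution}
\mu(\{H>\lambda\})\lesssim\Theta(\lambda)+\lambda^{-2}\|V\|_1^2,\qquad\forall\,\lambda\ge\lambda_0 .
\end{equation}
For $\lambda<\lambda_0$ we simply use $\mu(\{H>\lambda\})\le1$. Since $\Theta(\lambda)\le m/\lambda$, we get $\lambda\,\mu(\{H>\lambda\})\lesssim\lambda_0$ for all $\lambda>0$. This proves (ii).

Let $f\in L^q(B)$ with $1<q<2$. Then $m\le\|f\|_q$, and \eqref{distribution} and \eqref{theta2} give
\begin{equation}\label{Lq}
\int_{\frac12B}H^q\lesssim\lambda_0^q+\int_{\lambda_0}^\infty\lambda^{q-1}\big(\Theta(\lambda)+\lambda^{-2}\|V\|_1^2\big)\,d\lambda\lesssim\|f\|_q^q+\|V\|_1^q .
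\end{equation}
If $|f|\log(e+|f|)\in L^1(B)$, then
$$\int_{\lambda_0}^\infty\Theta(\lambda)\,d\lambda\le\int_B|f|\Big(1+\log^+\frac{|f|}{\lambda_0}\Big)<\infty ,$$
and \eqref{distribution} shows that $H\in L^1(\frac12B)$.

\subsection{Completion of the proof}

It remains to identify the approximate gradient with the weak gradient. In cases (i) and (iii) we have $f\in L^1(B)$ and $H\in L^1(\frac12B)$. By dominated convergence,
$$\lambda\Theta(\lambda)=\int_B\min\{|f|,\,f^2/\lambda\}\to0\qquad\mbox{as }\lambda\to\infty .$$
The fields $W_\lambda$ and $V$, and their gradients, agree a.e. outside $\Omega_\lambda$. So the Cauchy-Schwarz inequality and \eqref{good-est} give
$$\int_{\frac12B}\big(|W_\lambda-V|+|\nabla W_\lambda-\nabla V|\big)\lesssim\int_{\Omega_\lambda\cap\frac12B}H+\lambda\Theta(\lambda)+\Theta(\lambda)^{1/2}\|V\|_1\to0 .$$
Hence $V\in W^{1,1}(\frac12B)$, with weak gradient $\nabla V$. This proves (iii) and, together with \eqref{Lq}, part (i) for $q<2$.

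For $q=2$, \eqref{theta1} and \eqref{good-est} bound $W_\lambda$ in $W^{1,2}(\frac12B)$ by $C(\|f\|_2+\|V\|_1)$, uniformly in $\lambda$. The limit $V$ obeys the same bound. The proof of Theorem \ref{main} is complete. \qed

\section{Proofs of Theorems \ref{first} and \ref{parabolic}}

\subsection{The first order Riesz transform}

\begin{proof}[Proof of Theorem \ref{first}]
Let $q=p'$. By \eqref{neumann} and the convexity of $F$, the pair $(u,f)$ satisfies the hypothesis of Proposition \ref{rellich}, which gives the estimate.

Now let $1\le q<p'$ and $\lambda>0$. Apply Proposition \ref{obstacle} in setting (II) with $\ell\equiv\lambda$. By (b) and (c),
$$\mu(\Omega)\le\lambda^{-p'}\|g\|_{p'}^{p'}\le p'\,\Theta_{p'}(\lambda).$$
By (a) and Proposition \ref{rellich}, $w_0\in W^{1,p}_\loc(M)$ and
$$\|\nabla w_0\|_p^p\le p'\Lambda^{p'}\lambda^{p'}\Theta_{p'}(\lambda).$$
We have $u_0=w_0$ outside $\Omega$, and $\Theta_{p'}(\lambda)\to0$ as $\lambda\to\infty$ by \eqref{theta1}. So $u_0$ has an approximate gradient, which equals $\nabla w_0$ a.e. outside $\Omega$. Since $(p-1)p'=p$, we conclude that
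$$\mu\big(\{|\nabla u_0|^{p-1}>\lambda\}\big)\le\mu(\Omega)+\lambda^{-p'}\|\nabla w_0\|_p^p\le p'(1+\Lambda^{p'})\,\Theta_{p'}(\lambda).$$
The case $q=1$ now follows from \eqref{theta1}, and the case $1<q<p'$ from \eqref{theta2}.
\end{proof}

\subsection{Maximal regularity}

We use the following theorem of Brezis \cite[Theorem 3.6]{br}. For every $g\in L^2(X\times(0,T))$, the problem $\partial_tw+\partial\ce(w)\ni g$, $w(0)=0$, has a unique solution $w\in W^{1,2}(0,T;L^2(X))$, and
\begin{equation}\label{brezis}
\|\partial_tw\|_2\le\|g\|_2 .
\end{equation}
By monotonicity of $\partial\ce$, two such solutions satisfy
$$\|w(t)-\tilde w(t)\|_{L^2(X)}\le\int_0^t\|g(s)-\tilde g(s)\|_{L^2(X)}\,ds .$$

\begin{proof}[Proof of Theorem \ref{parabolic}]
The case $q=2$ is \eqref{brezis}. For the other cases, fix $\lambda>0$. All norms and measures below, as well as $\Theta_2$, refer to $X\times(0,T)$. Since $\tau_\epsilon$ is Lipschitz, Picard iteration gives a solution of
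$$\partial_tw_\epsilon+\partial\ce(w_\epsilon)\ni g_\epsilon:=\lambda\tau_\epsilon(v_\epsilon),\qquad v_\epsilon:=u-w_\epsilon,\qquad w_\epsilon(0)=0 .$$
Subtract this equation from that of $u$, and test with $\tau_\epsilon(v_\epsilon)$. By $(T)$,
$$\int_0^T\!\!\int_X(f-g_\epsilon)\,\tau_\epsilon(v_\epsilon)\ge\int_0^T\!\!\int_X\tau_\epsilon(v_\epsilon)\,\partial_tv_\epsilon=\int_X\int_0^{v_\epsilon(T)}\tau_\epsilon(s)\,ds\,d\mu\ge0 .$$
Lemma \ref{young} and \eqref{brezis} then give
\begin{equation}\label{par}
\|\partial_tw_\epsilon\|_2^2\le\|g_\epsilon\|_2^2\le2\lambda^2\Theta_2(\lambda).
\end{equation}

Write $v_\epsilon=\epsilon g_\epsilon/\lambda+z_\epsilon$, where $z_\epsilon=(|v_\epsilon|-\epsilon)_+\sgn v_\epsilon$. Then $|g_\epsilon|\le\lambda$, and $g_\epsilon=\lambda\sgn z_\epsilon$ wherever $z_\epsilon\ne0$. Hence $(g_\epsilon-g_\delta)(z_\epsilon-z_\delta)\ge0$. By the monotonicity of $\partial\ce$,
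\begin{align*}
\tfrac12\|w_\epsilon(t)-w_\delta(t)\|^2_{L^2(X)}&\le-\int_0^t\!\!\int_X(g_\epsilon-g_\delta)(v_\epsilon-v_\delta)\\
&\le\lambda^{-1}\|g_\epsilon-g_\delta\|_2\,\|\epsilon g_\epsilon-\delta g_\delta\|_2 .
\end{align*}
By \eqref{par}, the right-hand side tends to zero as $\epsilon,\delta\to0$. So $w_\epsilon$ converges in $C([0,T];L^2(X))$, and a.e. along a subsequence, to a function $w$ with $\|\partial_tw\|_2^2\le2\lambda^2\Theta_2(\lambda)$.

On $\Omega:=\{u\ne w\}$ we have $|g_\epsilon|\to\lambda$ a.e. along this subsequence. By \eqref{par} and Fatou's lemma, $\Omega$ has measure at most $2\Theta_2(\lambda)$. For a.e. $x$, the function $t\mapsto(u-w)(x,t)$ is absolutely continuous, so $\partial_tu=\partial_tw$ a.e. outside $\Omega$. Chebyshev's inequality now shows that $\{|\partial_tu|>\lambda\}$ has measure at most $4\Theta_2(\lambda)$. The theorem follows from \eqref{theta1} and \eqref{theta2}.
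\end{proof}

\end{document}
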